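\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathscr D}
\newcommand{\V}{\mathscr V}
\newcommand{\spd}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Spacetimes without constant mean curvature hypersurfaces]{Open sets of vacuum spacetimes without hypersurfaces of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Constant mean curvature, Lorentzian manifold, Einstein constraint equations}

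\begin{abstract}
We prove that the existence of a closed hypersurface of constant mean curvature is not a generic property of spatially compact, four-dimensional vacuum spacetimes. If the Cauchy hypersurface has two aspherical prime summands, it fails on an open and closed set of initial data. If the cosmological constant is positive, it fails on an open set for every orientable spatial topology.
\end{abstract}
\maketitle

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Much of mathematical cosmology starts from a Cauchy hypersurface of constant mean curvature. On such a hypersurface the constraint equations decouple, and the mean curvature is a natural time function for the evolution. Gerhardt \cite{Ge83} proved that these hypersurfaces exist whenever there are barriers; see also \cite{Ba84}, and \cite{EH,Ge00} for proofs by curvature flows. Galloway and Ling \cite{GL25} constructed barriers from the strong energy condition, future completeness, and one Cauchy hypersurface of non-negative mean curvature. The underlying question is whether the Einstein equations themselves provide barriers.

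They do not always do so. Bartnik \cite{Ba88} found a dust spacetime without a Cauchy hypersurface of constant mean curvature, and Chru\'sciel, Isenberg and Pollack \cite{CIP} found a vacuum spacetime with this property on $T^3\# T^3$. Ling and Ohanyan \cite{LO1,LO2} extended both constructions to other topologies. These vacuum examples have an isometry that reverses time, and the proof depends on it: a hypersurface of constant mean curvature and its mirror image would be barriers for a maximal hypersurface, which the topology excludes. A perturbation of the data destroys this argument. It therefore remained possible that generic vacuum spacetimes do contain a hypersurface of constant mean curvature. This problem is discussed at length by Dilts and Holst \cite{DH}, and to our knowledge it has been open.

We answer it in the negative. Suppose that a closed oriented three-manifold has at least two aspherical prime summands. Then its space of vacuum data has a non-empty open and closed subset on which the mean curvature of \emph{every} closed space-like hypersurface of the development changes sign. Such spacetimes cannot even be deformed, through solutions, into spacetimes with a slice of constant mean curvature. For a positive cosmological constant we obtain an open set of counterexamples on every closed oriented three-manifold, including the sphere. For vanishing cosmological constant and at most one aspherical summand the problem is not decided here.

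The first result needs no information about the long-time evolution. We show that, under the dominant energy condition, an aspherical summand which contracts cannot be deformed into one which expands, whatever happens in the other summands. A hypothetical deformation is spread out slowly along an infinite cyclic covering, where it produces a stable marginally trapped surface of forbidden topology.

The closest earlier result is due to Gl\"ockle \cite{Gl}, see also \cite{AG}. He showed by spinor methods that on an enlargeable spin manifold data which expand everywhere cannot be deformed into data which contract everywhere, if the strict dominant energy condition is to be preserved. We have to treat the summands separately and to allow equality in the energy condition. Turning a path into a long cylinder is a device of Gromov and Lawson \cite{GrL}. Minimal surfaces in coverings of an expanding slice were used as trapped surfaces by Galloway and Ling \cite{GL18}. Our second result localizes an argument of Andersson and Galloway \cite{AnG}.

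Section~\ref{S1} fixes the notation, and Section~\ref{S2} contains the precise statements. In Section~\ref{S3} we reduce the dominant energy condition to its strict form, and in Section~\ref{S4} we derive the obstruction. The vacuum data are constructed in Section~\ref{S5}. Section~\ref{S6} deals with a positive cosmological constant and arbitrary topology.

\section{Notations and definitions}\label{S1}

All manifolds and tensor fields are smooth. By $S$ we denote a closed, connected, oriented three-manifold, and by $(N,\bar g)$ a globally hyperbolic spacetime of signature $(-,+,+,+)$ with a space-like Cauchy hypersurface $S$. Its curvature tensor is $\bar R(U,W)=[\nabla_U,\nabla_W]-\nabla_{[U,W]}$ and its Einstein tensor is $G$. Greek indices refer to $N$ and Latin indices to a hypersurface, whose covariant derivative is denoted by $D$.

A \emph{closed space-like hypersurface} $M$ is understood to be connected and immersed. Its second fundamental form $h=\spd{\nabla_\cdot\nu}{\cdot}$ is taken with respect to the \emph{future} directed normal $\nu$, so that $H=\tr h>0$ means expansion. This is opposite to the convention of \cite{Ge00}.

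An \emph{initial data set} $d=(g,h)$ on $S$ consists of a Riemannian metric and a symmetric two-tensor. Its energy and momentum densities are
\begin{equation}\label{muJ}
\mu=\tfrac12(R+H^2-\abs h^2),\qquad J=\dv h-DH,
\end{equation}
where $J$ is regarded as a one-form. For the data induced on a hypersurface of $N$, the equations of Gau{\ss} and Codazzi give $\mu=G(\nu,\nu)$ and $J=G(\nu,\cdot)$. We set
\begin{equation}
\begin{gathered}
\D=\{d:\mu\ge\abs J\},\qquad \D_+=\{d:\mu>\abs J\},\\
\V_\Lambda=\{d:\mu=\Lambda,\ J=0\},
\end{gathered}
\end{equation}
and write $\D(S)$ etc.\ if the manifold has to be specified. Unless otherwise stated these sets carry the $C^2\times C^1$ topology. Thus $\D_+$ is an open subset of a normed space, and $\V_\Lambda\subset\D$ if $\Lambda\ge0$.

If $N$ satisfies the dominant energy condition, then all induced data belong to $\D$. The \emph{development} of $d\in\V_\Lambda$ is its maximal globally hyperbolic development as a solution of $\bar R_{\alpha\beta}=\Lambda\bar g_{\alpha\beta}$. It satisfies the dominant energy condition if $\Lambda\ge0$.

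A \emph{surface} $\Sigma$ is closed, embedded and oriented, but possibly disconnected. If $n$ is its positive unit normal in an initial data set, its \emph{null expansion} is
\begin{equation}
\theta=\dv_\Sigma n+\tr_\Sigma h .
\end{equation}

\begin{definition}
Let $\hat S$ be a connected finite covering of $S$. A surface $\Sigma\subset\hat S$ is \emph{essential} if its class in $H_2(\hat S;\R)$ is not a linear combination of classes of maps $S^2\to\hat S$. Data on $S$ have a \emph{contracting}, resp.\ \emph{expanding}, essential surface if there is such a $\Sigma$, in some $\hat S$, on which the lifted data satisfy $\theta<0$, resp.\ $\theta>0$.
\end{definition}

The preimage of an essential surface in a further finite covering is again essential, since it projects to a positive multiple of the original class. The finite coverings of $S^2\times S^1$ contain no essential surface.

\begin{lem}\label{Lcauchy}
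Let $M$ be a closed space-like hypersurface in $N$.

\textup{(i)} $M$ lifts to a Cauchy hypersurface in a finite covering of $N$.

\textup{(ii)} If $M$ is a Cauchy hypersurface, it can be joined to $S$ by a smooth family of space-like Cauchy hypersurfaces.
\end{lem}

\begin{proof}
By \cite{BS}, every space-like Cauchy hypersurface is the zero set of a function with past directed time-like gradient that maps each inextendible causal curve onto $\R$. Let $x^0$ be such a function for $S$. Its gradient lines identify $N$ with $\R\times S$.

(i) The projection $M\to S$ is a local diffeomorphism, hence a finite covering. In the corresponding covering $\R\times M$ of $N$ the hypersurface lifts to a space-like graph $x^0=u(x)$. Along an inextendible future directed causal curve, $x^0-u$ takes all real values and has positive derivative at each zero. Hence it vanishes exactly once.

(ii) Let $\tau$ be a function of the same kind for $M$. Then $(1-s)x^0+s\tau$, $0\le s\le1$, is again of this kind. Its zero set is a space-like Cauchy hypersurface, and it is a graph over $S$ which depends smoothly on $s$.
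\end{proof}

\section{The non-existence problem}\label{S2}

Let $a(S)$ be the number of aspherical summands in the prime decomposition of $S$. For example, $a(T^3\#T^3)=2$. Our main result is

\begin{thm}\label{Tmain}
Let $a=a(S)\ge2$ and $\Lambda\ge0$. Then $\V_\Lambda(S)$ contains $2^a-2$ pairwise disjoint, non-empty subsets, each of them open and closed, with the following property. In the development of any data in these sets, the mean curvature of every closed space-like hypersurface takes both positive and negative values.
\end{thm}

In particular these spacetimes contain no closed hypersurface of constant mean curvature. No construction of initial data whose mean curvature has a sign can produce any of them. The theorem will be deduced from the following criterion, which also applies in the presence of matter.

\begin{thm}\label{Tobs}
Let $N$ satisfy the dominant energy condition and let $\pi_2(S)\ne0$. Suppose that the data induced on $S$, or any other data in the same connected component of $\D(S)$, have a contracting essential surface. Then every closed space-like hypersurface in $N$ has a point where $H<0$.

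The same holds with ``expanding'' and $H>0$ in place of ``contracting'' and $H<0$.
\end{thm}

\begin{rem}
Some condition on the topology is needed. If $(g,h)$ are expanding Kasner data on $T^3$, then $(g,sh)$, $-1\le s\le1$, is a path of vacuum data along which a suitable flat two-torus changes from contracting to expanding.
\end{rem}

For $\Lambda>0$ an open set of counterexamples exists regardless of the topology.

\begin{thm}\label{Tpos}
Let $\Lambda>0$ and let $S$ be any closed, connected, oriented three-manifold. Then $\V_\Lambda(S)$ contains a non-empty subset, open in the $C^\infty$ topology, with the following property. In the development of any data in this set, every closed space-like hypersurface has points where $H>\sqrt{3\Lambda}$ and points where $H<-\sqrt{3\Lambda}$.
\end{thm}

\section{The strict energy condition}\label{S3}

The argument in the next section requires $\mu>\abs J$, whereas we are mainly interested in $\mu=\abs J=0$. We therefore compare the connected components of $\D$ with those of $\D_+$.

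Let $d=(g,h)\in\D$, and let $e=(\gamma,p)$ be a pair of symmetric two-tensors. Denote by $\dot\mu$ and $\dot J$ the derivatives of $\mu$ and $J$ along $d+\epsilon e$ at $\epsilon=0$, and put
\begin{equation}
\hat J=\dot J-\tfrac12\gamma(J,\cdot),\qquad
m(d,e)=\min_S\,\{\mu+\dot\mu-\abs{J+\hat J}\}.
\end{equation}
The correction in $\hat J$, due to Corvino and Huang \cite{CH}, accounts for the change of the norm: at $d+\epsilon e$ the momentum density has length $\abs{J+\epsilon\hat J}_g+O(\epsilon^2)$. Since $d\in\D$, the triangle inequality gives
\begin{equation}\label{gain}
(\mu-\abs J)(d+\epsilon e)\ge\epsilon\, m(d,e)-c\,\epsilon^2
\end{equation}
for small $\epsilon\ge0$, where $c$ is locally uniform in $d$ and $e$. The function $m$ is continuous, and it is concave in $e$.

The first lemma is a version, for closed manifolds, of the alternative studied by Huang and Lee \cite{HL}.

\begin{lem}\label{Lalt}
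Let $d\in\D$ and suppose that $m(d,e)\le0$ for all $e$. Then there are a function $w>0$ and a vector field $X$ on $S$, with $\abs X\le w$, such that the metric
\begin{equation}\label{stat}
\bar g=-w^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)
\end{equation}
on $\R\times S$ induces the data $d$ on the slices and satisfies
\begin{equation}\label{dust}
\bar R_{\alpha\beta}=\mu w^{-2}\xi_\alpha\xi_\beta,\qquad \xi=\partial_t=w\nu+X .
\end{equation}
The Killing field $\xi$ is null wherever $\mu>0$.
\end{lem}

\begin{proof}
In the space of continuous sections $(\alpha,\beta)$ of $\R\oplus T^*S$, the affine subspace of all $(\mu+\dot\mu,J+\hat J)$ does not meet the open convex cone $\{\alpha>\abs\beta\}$. By the Hahn--Banach theorem there is a non-zero pair of distributions $(w,X)$, non-negative on that cone, such that
\begin{equation}\label{HB}
\int_S\{w\dot\mu+\hat J(X)\}=0\quad\text{for all }e,\qquad \int_S\{w\mu+J(X)\}\le0 .
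\end{equation}

Let $Q(A,B)=\tr A\tr B-\spd AB$, a non-degenerate form on symmetric tensors. For $\gamma=0$ the first integral equals $\int_SQ(wh+\frac12\mathcal L_Xg,p)$. Hence
\begin{equation}\label{KID}
\mathcal L_Xg=-2wh .
\end{equation}
For $p=0$ we find that $D^2w-(\Delta w)g$ is a linear expression in $w$, $X$ and $DX$ with smooth coefficients. Taking the trace solves this equation for $D^2w$, and differentiating \eqref{KID} expresses $D^2X$ in terms of $w$, $Dw$ and $X$. Thus $\Psi=(w,X,Dw,DX)$ satisfies a linear system $D\Psi=A\Psi$. It follows that $\Psi$ is smooth and has no zeros.

Non-negativity on the cone now means $\abs X\le w$. At a zero of $w$ we would have $Dw=0$, $X=0$ and $DX=0$. Therefore $w>0$. Furthermore, $w\mu+J(X)\ge0$, so that \eqref{HB} implies
\begin{equation}\label{slack}
w\mu+J(X)=0,\qquad\text{and hence}\qquad J=-\mu w^{-1}\spd X\cdot .
\end{equation}
It also implies $\abs X=w$ wherever $\mu>0$. By \eqref{KID} the metric \eqref{stat} induces $d$.

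It remains to compute the tangential part $G^\top$ of the Einstein tensor. Keep $w$ and $X$ fixed, let $(g,h)$ vary, and put $k=-\frac1{2w}\mathcal L_Xg$. An integration by parts gives
\begin{equation}
\int_S\{w\mu+J(X)\}=\frac12\int_Sw\{R-Q(k,k)\}+\frac12\int_Sw\,Q(h-k,h-k).
\end{equation}
The last integral is stationary at $d$. The first term on the right is the Einstein--Hilbert action $\frac12\int_Sw\bar R$ of \eqref{stat} per unit time, so its derivative in the direction $e$ is $-\frac12\int_Sw\spd{G^\top}\gamma$. The derivative of the left-hand side is $\frac12\int_S\gamma(J,X)$, by \eqref{HB} and \eqref{slack}. Thus $G_{ij}=\mu w^{-2}X_iX_j$.

Together with $G(\nu,\nu)=\mu$ and $G(\nu,\cdot)=J$, this shows $G_{\alpha\beta}=\mu w^{-2}\xi_\alpha\xi_\beta$. This tensor is trace free, and \eqref{dust} follows.
\end{proof}

\begin{lem}\label{Lpar}
The vector field $\xi$ in Lemma~\ref{Lalt} is parallel.
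\end{lem}

\begin{proof}
Let $F_{\alpha\beta}=\nabla_\alpha\xi_\beta$ and $V=\spd\xi\xi$. Since $\xi$ is a Killing field and $\bar R_{\alpha\beta}\xi^\beta=0$, the two-form $F$ is divergence free, and
\begin{equation}
V_\alpha=2F_{\alpha\beta}\xi^\beta,\qquad \nabla^\alpha V_\alpha=2F_{\alpha\beta}F^{\alpha\beta},\qquad \xi^\beta\nabla_\beta V_\alpha=-F_{\alpha\beta}V^\beta .
\end{equation}
Consequently the Maxwell tensor $T_{\alpha\beta}=F_{\alpha\gamma}F_\beta{}^\gamma-\frac14F_{\gamma\delta}F^{\gamma\delta}\bar g_{\alpha\beta}$ satisfies
\begin{equation}
T_{\alpha\beta}\xi^\beta=-\nabla^\beta\bigl\{\tfrac12VF_{\alpha\beta}+\tfrac18(\xi_\alpha V_\beta-\xi_\beta V_\alpha)\bigr\}.
\end{equation}
This is the divergence of a two-form, so $\int_ST(\xi,\nu)=0$ by Stokes' theorem.

In terms of the electric and magnetic parts of $F$, the integrand is $\frac w2(\abs E^2+\abs B^2)$ minus the product of $X$ with the Poynting vector. It is non-negative, and therefore it vanishes. At a point where $F\ne0$ this forces $\abs X=w$, $\abs E=\abs B$ and $E\perp B$, with $X$ in the direction of the Poynting vector. In other words, $\xi$ is null there and
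\begin{equation}\label{nullF}
\nabla_W\xi=\spd\xi W b-\spd bW\xi\qquad\text{for all }W,
\end{equation}
with some vector $b\perp\xi$.

In particular $dV=0$ everywhere. If $V<0$, we conclude that $F=0$. Suppose then that $V=0$. By \eqref{nullF} there is a smooth function $q\ge0$, independent of $t$, with
\begin{equation}\label{q}
\spd{\nabla_W\xi}{\nabla_W\xi}=q\spd\xi W^2\qquad\text{for all }W,
\end{equation}
and $q$ vanishes exactly where $F$ does.

At a point where $q>0$, write $b=\sqrt q\,e_1$. Complete $e_1$ to an orthonormal pair $e_1,e_2\perp\xi$, and let $W\perp e_1,e_2$ be null with $\spd\xi W=1$. Set $r_A=\spd{\bar R(e_A,\xi)W}{e_A}$ for $A=1,2$. The Killing identity $\nabla^2_{U,W}\xi=\bar R(U,\xi)W$ and $\nabla^2V=0$ yield $\spd{\bar R(W,\xi)W}\xi=-q$. By \eqref{dust} we have
\begin{equation}
\begin{aligned}
0&=\overline{\mathrm{Ric}}(\xi,W)=r_1+r_2-q,\\
0&=\overline{\mathrm{Ric}}(e_A,e_A)=2r_A+\spd{\bar R(e_2,e_1)e_1}{e_2},
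\end{aligned}
\end{equation}
so that $r_1=r_2=q/2$.

We now differentiate \eqref{q} in the direction $e_1$, with $W$ transported in parallel. Since $\nabla_W\xi=\sqrt q\,e_1$ and $\nabla_{e_1}\xi=-\sqrt q\,\xi$, we obtain $2\sqrt q\,r_1=e_1(q)-2q^{3/2}$, i.e.,
\begin{equation}
e_1(q)=3q^{3/2}.
\end{equation}
Thus $q$ has no positive maximum. Since $S$ is compact, $q=0$.
\end{proof}

\begin{prop}\label{Pcomp}
Suppose that $\pi_2(S)\ne0$ and that $S$ is not $S^2\times S^1$. Then every connected component of $\D$ is open in $\D$. It contains exactly one component of $\D_+$, and that component is dense in it.
\end{prop}

\begin{proof}
We claim that for every $d\in\D$ there is an $e$ with $m(d,e)>0$. Otherwise the preceding lemmas apply, and $\xi$ is parallel.

If $\xi$ is time-like, then $\mu=0$, and \eqref{stat} is locally the product of a line and a Ricci flat three-manifold. The orbit space $S$ then carries a flat metric, so $\pi_2(S)=0$. If $\xi$ is null, then $\spd\xi\cdot$ restricts to a closed one-form on $S$ without zeros, and $S$ fibres over the circle by Tischler's theorem \cite{Ti}. Then $\pi_2(S)=0$ or $S=S^2\times S^1$. This proves the claim.

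By \eqref{gain}, $d+\epsilon e\in\D_+$ for all small $\epsilon>0$. Let $[d]$ be the component of $\D_+$ containing these points. It does not depend on $e$, because $m$ is concave in $e$.

For all $d'\in\D$ near $d$ we may use the same $e$ and the same interval $0<\epsilon\le\epsilon_0$. Since the components of $\D_+$ are open, $d'+\epsilon_0e$ lies in $[d]$ if $d'$ is close enough to $d$. Hence $d\mapsto[d]$ is locally constant on $\D$. Each fibre of this map is connected, because $d$ is the endpoint of a segment in $[d]$. The fibres are therefore the components of $\D$, and they have the stated properties.
\end{proof}

\section{An obstruction to barriers}\label{S4}

We need the following existence theorem of Andersson and Metzger \cite{AM}; see also Eichmair \cite{Ei}.

\begin{thm}\label{Tmots}
Let $(\Omega,g,h)$ be a compact, connected, oriented three-dimensional initial data set whose boundary is the disjoint union of two non-empty closed surfaces $\Sigma_-$ and $\Sigma_+$. Suppose that $\theta<0$ on $\Sigma_-$ for the normal pointing into $\Omega$, and that $\theta>0$ on $\Sigma_+$ for the normal pointing out of $\Omega$. Then $\Omega$ contains a smooth embedded stable surface with $\theta=0$ which is homologous to $\Sigma_-$.
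\end{thm}

Stability means that on each component $\Sigma$ there is a function $\varphi>0$ with
\begin{equation}
-\Delta\varphi+2\spd Z{D\varphi}+\{K-\mu-J(n)-\tfrac12\abs\chi^2+\dv Z-\abs Z^2\}\varphi\ge0 .
\end{equation}
Here $K$ is the Gaussian curvature, $\chi$ the null second fundamental form, and $Z$ the tangential part of $h(n,\cdot)$. Dividing by $\varphi$ and integrating, as in \cite{GS}, we get
\begin{equation}\label{sphere}
\int_\Sigma K\ge\int_\Sigma\{\mu+J(n)+\tfrac12\abs\chi^2+\abs{Z-D\log\varphi}^2\}.
\end{equation}
Hence every component is a sphere if $\mu>\abs J$.

\begin{prop}\label{Pkey}
Let $\pi_2(S)\ne0$, and let $\Sigma$ be an essential surface in a finite covering $\hat S$. Suppose that $d_0,d_1\in\D(S)$, and that on $\Sigma$ we have $\theta<0$ for $d_0$ and $\theta>0$ for $d_1$. Then $d_0$ and $d_1$ lie in different components of $\D(S)$.
\end{prop}

\begin{proof}
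Suppose they lie in the same component. Since $\Sigma$ is essential, $S$ is not $S^2\times S^1$. The conditions on $\theta$ are open, so by Proposition~\ref{Pcomp} we may assume that $d_0$ and $d_1$ lie in the same component of $\D_+$.

Join them by a polygonal path in $\D_+$. After reparametrization this is a smooth family $d_s$, $s\in\R$, equal to $d_0$ for $s\le0$ and to $d_1$ for $s\ge1$. There is a $\delta>0$ such that $\mu-\abs J\ge2\delta$ for all $s$.

Using a tubular neighbourhood of $\Sigma$, choose a smooth map $\phi:\hat S\to\R/\Z$ for which $0$ is a regular value, $\phi^{-1}(0)=\Sigma$, and $\phi$ increases in the direction $n$. Let
\begin{equation}
\tilde S=\{(x,t)\in\hat S\times\R:\ \phi(x)=t \bmod 1\}
\end{equation}
be the associated infinite cyclic covering. The function $t$ is proper on $\tilde S$, and each of its integer level sets projects diffeomorphically onto $\Sigma$. The form $dt$ is the lift of a form on $\hat S$.

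We lift the $d_s$ to $\tilde S$ and define, for a large integer $L$, new data by
\begin{equation}\label{slow}
\tilde d(y)=d_{t(y)/L}(y),\qquad y\in\tilde S .
\end{equation}
At a point $y$, the two-jet of $\tilde d$ differs by $O(L^{-1})$ from the two-jet of the fixed data set $d_s$ with $s=t(y)/L$. This holds uniformly in $y$, because $\hat S$ is compact. Hence $\tilde d$ satisfies $\mu-\abs J\ge\delta$ if $L$ is large.

Consider the compact region $\Omega=\{-1\le t\le L+1\}$. Near $\Sigma_-=\{t=-1\}$ the data are $d_0$, and near $\Sigma_+=\{t=L+1\}$ they are $d_1$. Thus $\theta<0$ on $\Sigma_-$ and $\theta>0$ on $\Sigma_+$, for the normals in the direction of increasing $t$.

Let $\Omega'$ be a component of $\Omega$ which meets $\Sigma_-$. If it also meets $\Sigma_+$, then $\Sigma_-\cap\Omega'$ is homologous to a union of spheres, by Theorem~\ref{Tmots} and \eqref{sphere}. If it does not, then $\Sigma_-\cap\Omega'$ is a boundary. Summing over the components and projecting to $\hat S$, we find that the class of $\Sigma$ is a sum of classes of spheres. This contradicts the assumption that $\Sigma$ is essential.
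\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tobs}]
Let $d_0$ be data with a contracting essential surface $\Sigma$, in the same component of $\D(S)$ as the data induced on $S$. Suppose that $M$ is a closed space-like hypersurface with $H\ge0$.

All assumptions are inherited by finite coverings. By Lemma~\ref{Lcauchy}(i) we may therefore assume that $M$ is a Cauchy hypersurface. By Lemma~\ref{Lcauchy}(ii) and the dominant energy condition, the data $(g,h)$ of $M$, pulled back to $S$, lie in the component of $d_0$.

Now consider the data $(g,h+sg)$ for $s\ge0$. From \eqref{muJ} we obtain
\begin{equation}\label{ray}
\mu_s=\mu+2sH+3s^2,\qquad J_s=J,\qquad \theta_s=\theta+2s .
\end{equation}
Since $H\ge0$, this ray stays in $\D$. For large $s$ it satisfies $\theta_s>0$ on $\Sigma$, in contradiction to Proposition~\ref{Pkey}.

If $\Sigma$ is expanding and $H\le0$, we argue in the same way with $s\le0$.
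\end{proof}

\section{Construction of the vacuum data}\label{S5}

A \emph{KID} on an open subset of a vacuum data set is a pair $(w,X)$ in the kernel of the formal adjoint of the linearized constraint map. It satisfies \eqref{KID}, and it extends to a Killing field on the domain of dependence \cite{Mo}. We use the gluing theorem of Chru\'sciel, Isenberg and Pollack \cite{CIP} in the following form.

\begin{thm}\label{Tglue}
Consider two vacuum data sets with the same cosmological constant, and in each of them a smooth ball without non-trivial KIDs. Then the connected sum, formed inside these balls, carries smooth vacuum data which coincide with the given data outside the balls.
\end{thm}

\begin{lem}\label{Lseed}
Every closed connected three-manifold $P$ has a metric with $R=-6$, and a ball $B$, such that no non-empty open subset of $B$ carries a non-trivial conformal Killing field.
\end{lem}

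\begin{proof}
There is a metric of negative scalar curvature on $P$, cf.\ \cite{Au}. Beig, Chru\'sciel and Schoen \cite{BCS} showed that an arbitrarily $C^2$-small perturbation removes all local conformal Killing fields in a neighbourhood of a given point. The perturbed metric still has negative scalar curvature, so it is conformal to a metric with $R=-6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Write $S=P_0\#P_1\#\cdots\#P_a$, where $P_1,\dots,P_a$ are the aspherical prime summands and $P_0$ may be a sphere. Then $\pi_2(S)\ne0$. On each $P_j$ choose $g_j$ and $B_j$ as in Lemma~\ref{Lseed}.

Let $\lambda=(1+\Lambda/3)^{1/2}$. For signs $\epsilon=(\epsilon_1,\dots,\epsilon_a)\in\{\pm1\}^a$ and $\epsilon_0=1$, the pairs
\begin{equation}\label{seed}
(g_j,\ \epsilon_j\lambda g_j),\qquad 0\le j\le a,
\end{equation}
belong to $\V_\Lambda(P_j)$. For a KID of these data, \eqref{KID} says that $X$ is a conformal Killing field and that $w$ is a constant multiple of $\dv X$. Hence no ball in $B_j$ carries a non-trivial KID.

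Let $j\ge1$. Every closed aspherical three-manifold has a finite covering with positive first Betti number. This follows from geometrization and Agol's theorem \cite{Ag}, see \cite{AFW}. Let $\hat P_j$ be such a covering of $P_j$, and minimize area in an integral class which is non-zero in $H_2(\hat P_j;\R)$. The minimizer is a sum of smooth, embedded, oriented minimal surfaces. One of them, $\Sigma_j$, is non-zero in $H_2(\hat P_j;\R)$. It does not depend on $\epsilon$, and for the data \eqref{seed} it satisfies
\begin{equation}\label{thetaj}
\theta=2\epsilon_j\lambda .
\end{equation}

The image of $\Sigma_j$ in $P_j$ is compact and has measure zero. Choose a ball in $B_j$ whose closure avoids this image, and choose $a$ balls in $B_0$ with disjoint closures. Applying Theorem~\ref{Tglue} $a$ times, we attach the $P_j$ to $P_0$ and obtain data $d_\epsilon\in\V_\Lambda(S)$ which agree with \eqref{seed} outside the chosen balls.

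Let $S\to P_j$ be the map that collapses the other summands into the ball chosen in $P_j$. It is surjective on fundamental groups, so the pull-back of $\hat P_j$ is a connected finite covering $\hat S_j$ of $S$. We may regard $\Sigma_j$ as a surface in $\hat S_j$, and \eqref{thetaj} holds for $d_\epsilon$. The induced map $\hat S_j\to\hat P_j$ sends the class of $\Sigma_j$ to a non-zero class. It annihilates the classes of spheres, since $\pi_2(\hat P_j)=0$. Hence $\Sigma_j$ is essential.

Let $\D_\epsilon$ be the component of $\D(S)$ containing $d_\epsilon$. These $2^a$ components are distinct, by \eqref{thetaj} and Proposition~\ref{Pkey}. They are open and closed in $\D(S)$ by Proposition~\ref{Pcomp}. The sets $\D_\epsilon\cap\V_\Lambda(S)$ are therefore disjoint, non-empty, and open and closed in $\V_\Lambda(S)$.

For the $2^a-2$ choices of $\epsilon$ in which both signs occur, $d_\epsilon$ has a contracting and an expanding essential surface. Both parts of Theorem~\ref{Tobs} then apply to the development of any element of $\D_\epsilon\cap\V_\Lambda(S)$.
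\end{proof}

\section{Positive cosmological constant}\label{S6}

After rescaling we may assume $\Lambda=3$. The role of the aspherical summands will now be taken by pieces of conformal infinity. Near a smooth future conformal boundary a vacuum metric can be written as
\begin{equation}\label{FG}
\bar g=\rho^{-2}(-d\rho^2+\sigma_\rho),\qquad 0<\rho\le\rho_0,
\end{equation}
where $-\partial_\rho$ is future directed and the Riemannian metrics $\sigma_\rho$ are smooth up to $\rho=0$. We call $\sigma=\sigma_0$ the boundary metric.

The Einstein equations imply $\partial_\rho\sigma_\rho=0$ at $\rho=0$. Hence the slices $\{\rho=\mathrm{const}\}$ satisfy
\begin{equation}\label{slices}
h_i^j=\delta_i^j+O(\rho^2),\qquad H=3-\tfrac14R_\sigma\rho^2+O(\rho^3),
\end{equation}
where the second relation follows from the first and from $\mu=3$.

\begin{definition}
A vacuum spacetime has a \emph{negative future end} if it contains an open subset isometric to $(0,\rho_0)\times U$ with a metric of the form \eqref{FG}, and if the first Dirichlet eigenvalue of $-8\Delta_\sigma+R_\sigma$ is negative on some smooth domain $\Omega\Subset U$. A negative past end is defined by reversing time.
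\end{definition}

\begin{lem}\label{Lend}
If $N$ satisfies $\bar R_{\alpha\beta}=3\bar g_{\alpha\beta}$ and has a negative future end, then every closed space-like hypersurface in $N$ has a point where $H>3$.
\end{lem}

\begin{proof}
Suppose that $M$ satisfies $H\le3$. The assumptions are inherited by finite coverings, so we may assume that $M$ is a Cauchy hypersurface. Let $u$ be the Lorentzian distance from $M$, a continuous function on $I^+(M)$.

We first bound $u$ in the end. Choose $\Omega\Subset\Omega'\Subset U$. The $\rho$-lines are future inextendible, so $(0,\rho_1]\times\bar\Omega'\subset I^+(M)$ if $\rho_1$ is small. After decreasing $\rho_1$, every past inextendible causal curve starting in $(0,\rho_1]\times\bar\Omega$ stays in $(0,\rho_1]\times\Omega'$ until it reaches $\{\rho=\rho_1\}$. The length of this part is at most $\log(\rho_1/\rho)$, with equality for the $\rho$-lines. Consequently
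\begin{equation}\label{osc}
\abs{u+\log\rho}\le c\qquad\text{in }(0,\rho_1]\times\bar\Omega .
\end{equation}

Let $\varphi>0$ be the first Dirichlet eigenfunction on $\Omega$, with eigenvalue $\lambda_1<0$, and put $\psi=2\log\varphi$. For fixed $\rho$ the function $u(\rho,\cdot)+\psi$ attains its maximum at a point $x_\rho\in\Omega$. By \eqref{osc} these points stay in a compact subset of $\Omega$ as $\rho\to0$.

Next we construct support functions for $u$ at $y=(\rho,x_\rho)$. There is a maximizing normal geodesic from $M$ to $y$. Given $\epsilon>0$, bend a small piece of $M$ to the future at its foot point, so that the second fundamental form increases by $\frac\epsilon3g$. The bent piece has no focal points up to and including $y$. Its normal geodesics therefore define a smooth function $\tilde u\le u$ near $y$, with equality at $y$, for which $T=-\nabla\tilde u$ is a future directed unit vector field. The Raychaudhuri inequality
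\begin{equation}
T(\dv T)\le3-\tfrac13(\dv T)^2
\end{equation}
and the initial bound $3+\epsilon$ give $\dv T\le3+\epsilon$ at $y$.

Let $f$ be the restriction of $\tilde u$ to the slice through $y$, whose data we denote by $(g,h)$. Then $T=v\nu-Df$ with $v=(1+\abs{Df}^2)^{1/2}$. The tensor $\nabla T$ is symmetric and annihilates $T$, and its tangential part is $vh_{ij}-f_{ij}$. Since $\nu=v^{-1}(T+Df)$, we infer
\begin{equation}
\dv T=(g^{ij}-v^{-2}f^if^j)(vh_{ij}-f_{ij}).
\end{equation}

At $y$ we have $Df=-D\psi$ and $f_{ij}\le-\psi_{ij}$. We let $\epsilon\to0$ and use $g=\rho^{-2}\sigma_\rho$ together with \eqref{slices}, to obtain
\begin{equation}
\begin{aligned}
3&\ge(g^{ij}-v^{-2}\psi^i\psi^j)(vh_{ij}+\psi_{ij})\\
&=3+\rho^2\bigl\{\Delta_\sigma\psi+\tfrac12\abs{D\psi}_\sigma^2-\tfrac14R_\sigma\bigr\}+O(\rho^3)\\
&=3-\tfrac14\lambda_1\rho^2+O(\rho^3).
\end{aligned}
\end{equation}
The error terms are uniform because the $x_\rho$ stay in a compact subset of $\Omega$. For small $\rho$ this is a contradiction.
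\end{proof}

To produce negative ends which survive perturbations, we quote two known results. In both, closeness refers to the $C^\infty$ topology. The first is due to Friedrich \cite{Fr1,Fr2}; see also \cite{An}.

\begin{thm}\label{TFr}
Let $(P,\sigma)$ be a closed oriented Riemannian three-manifold. For small $\rho_0$ there is a vacuum metric \eqref{FG} on $(0,\rho_0]\times P$ with boundary metric $\sigma$.

Vacuum data on $P$ which are sufficiently close to those induced on $\{\rho=\rho_0\}$ also have a development with a smooth future conformal boundary. Its completed future can be identified with $[0,\rho_0]\times P$ in such a way that a rescaled metric is close to $\rho^2\bar g$.
\end{thm}

The second is the local deformation theorem of Corvino and Schoen \cite{CS} and of Chru\'sciel and Delay \cite{CD}.

\begin{thm}\label{TCS}
Let $d_0$ be vacuum data without non-trivial KIDs on a smooth annulus $A$. Let $d$ be vacuum data, defined near $\bar A$ and sufficiently close to $d_0$. Then there are smooth vacuum data, close to $d_0$, which agree with $d_0$ on the inner side of $A$ and with $d$ on the outer side.
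\end{thm}

\begin{proof}[Proof of Theorem~\ref{Tpos}]
We first work on an arbitrary closed, connected, oriented three-manifold $P$, with a metric $\sigma$ and a ball $B$ as in Lemma~\ref{Lseed}. Choose concentric balls $B_1\Subset B_2\Subset B_3\Subset B_4\Subset B$, and put
\begin{equation}
A=B_3\setminus\bar B_2,\qquad \Omega=P\setminus\bar B_4 .
\end{equation}
A point has capacity zero, so the first Dirichlet eigenvalue of $-8\Delta_\sigma-6$ on $\Omega$ is negative if $B_4$ is small. Fix an open set $U$ with $\Omega\Subset U\Subset P\setminus\bar B_3$.

Let $d_P$ be the data induced on $\{\rho=\rho_0\}$ by the solution in Theorem~\ref{TFr}. We take $\rho_0$ so small that the following two conditions hold.

(a) In the metric $\rho^2\bar g$, the causal past of $[0,\rho_0]\times\bar U$ meets the initial slice in a compact subset of $P\setminus\bar B_3$.

(b) The future domains of dependence of $B_1$ and of $A$ each contain a set $(0,\rho_0]\times B'$, where $B'\subset B$ is a ball.

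Then $d_P$ has no non-trivial KIDs on $B_1$ or on $A$. Indeed, a KID generates a Killing field $\xi$ on the domain of dependence. This is a conformal Killing field of $\rho^2\bar g$, so its two-jet satisfies a linear differential equation along the $\rho$-lines, and $\xi$ extends smoothly to $\{0\}\times B'$. The identity
\begin{equation}
\mathcal L_\xi(\rho^2\bar g)=2\rho^{-1}\xi(\rho)\,\rho^2\bar g
\end{equation}
shows that $\xi$ is tangent to the boundary. It restricts to a conformal Killing field of $\sigma$ on $B'$, which must be zero. A conformal Killing field that vanishes on a piece of a space-like hypersurface has vanishing two-jet there. Hence $\xi=0$.

We apply this construction to $P=S$ and to $P=S^3$, and in the second case we reverse the sign of the second fundamental form. Gluing inside the two balls $B_1$ by Theorem~\ref{Tglue}, we obtain vacuum data $d_*$ on $S\#S^3=S$.

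Let $d\in\V_3(S)$ be close to $d_*$. On the part $P\setminus\bar B_1$ of the first summand, $d$ is close to $d_P$. Theorem~\ref{TCS} provides vacuum data $d'$ on all of $P$ which are close to $d_P$ and equal to $d$ outside $B_3$. By Theorem~\ref{TFr}, the development of $d'$ has a smooth future conformal boundary whose metric is close to $\sigma$. The Dirichlet eigenvalue on $\Omega$ is still negative, and (a) remains valid.

Thus the future domain of dependence of $P\setminus\bar B_3$ contains a negative future end. This domain of dependence is determined by $d$ and embeds isometrically in the development of $d$. The same argument for the second summand shows that the development of $d$ has a negative past end.

Lemma~\ref{Lend} and its time reverse now show that every closed space-like hypersurface in this development has a point with $H>3$ and a point with $H<-3$. This holds for all $d$ in a neighbourhood of $d_*$.
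\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AG} B.~Ammann and J.~Gl\"ockle, \emph{Dominant energy condition and spinors on Lorentzian manifolds}, arXiv:2103.11032.

\bibitem{An} M.~T. Anderson, \emph{Existence and stability of even-dimensional asymptotically de Sitter spaces}, Ann. Henri Poincar\'e \textbf{6} (2005), 801--820.

\bibitem{AnG} L.~Andersson and G.~J. Galloway, \emph{dS/CFT and spacetime topology}, Adv. Theor. Math. Phys. \textbf{6} (2002), 307--327.

\bibitem{AM} L.~Andersson and J.~Metzger, \emph{The area of horizons and the trapped region}, Comm. Math. Phys. \textbf{290} (2009), 941--972.

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, European Mathematical Society, Z\"urich, 2015.

\bibitem{Au} T.~Aubin, \emph{M\'etriques riemanniennes et courbure}, J. Differential Geom. \textbf{4} (1970), 383--424.

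\bibitem{Ba84} R.~Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. \textbf{94} (1984), 155--175.

\bibitem{Ba88} R.~Bartnik, \emph{Remarks on cosmological spacetimes and constant mean curvature surfaces}, Comm. Math. Phys. \textbf{117} (1988), 615--624.

\bibitem{BCS} R.~Beig, P.~T. Chru\'sciel and R.~Schoen, \emph{KIDs are non-generic}, Ann. Henri Poincar\'e \textbf{6} (2005), 155--194.

\bibitem{BS} A.~N. Bernal and M.~S\'anchez, \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. \textbf{77} (2006), 183--197.

\bibitem{CD} P.~T. Chru\'sciel and E.~Delay, \emph{On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. Fr. \textbf{94} (2003).

\bibitem{CIP} P.~T. Chru\'sciel, J.~Isenberg and D.~Pollack, \emph{Initial data engineering}, Comm. Math. Phys. \textbf{257} (2005), 29--42.

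\bibitem{CH} J.~Corvino and L.-H. Huang, \emph{Localized deformation for initial data sets with the dominant energy condition}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem{CS} J.~Corvino and R.~Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006), 185--217.

\bibitem{DH} J.~Dilts and M.~Holst, \emph{When do spacetimes have constant mean curvature slices?}, arXiv:1710.03209.

\bibitem{EH} K.~Ecker and G.~Huisken, \emph{Parabolic methods for the construction of spacelike slices of prescribed mean curvature in cosmological spacetimes}, Comm. Math. Phys. \textbf{135} (1991), 595--613.

\bibitem{Ei} M.~Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. \textbf{83} (2009), 551--583.

\bibitem{Fr1} H.~Friedrich, \emph{Existence and structure of past asymptotically simple solutions of Einstein's field equations with positive cosmological constant}, J. Geom. Phys. \textbf{3} (1986), 101--117.

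\bibitem{Fr2} H.~Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. \textbf{107} (1986), 587--609.

\bibitem{GL18} G.~J. Galloway and E.~Ling, \emph{Topology and singularities in cosmological spacetimes obeying the null energy condition}, Comm. Math. Phys. \textbf{360} (2018), 611--617.

\bibitem{GL25} G.~J. Galloway and E.~Ling, \emph{A CMC existence result for expanding cosmological spacetimes}, Trans. Amer. Math. Soc. \textbf{378} (2025), 8055--8069.

\bibitem{GS} G.~J. Galloway and R.~Schoen, \emph{A generalization of Hawking's black hole topology theorem to higher dimensions}, Comm. Math. Phys. \textbf{266} (2006), 571--576.

\bibitem{Ge83} C.~Gerhardt, \emph{H-surfaces in Lorentzian manifolds}, Comm. Math. Phys. \textbf{89} (1983), 523--553.

\bibitem{Ge00} C.~Gerhardt, \emph{Hypersurfaces of prescribed mean curvature in Lorentzian manifolds}, Math. Z. \textbf{235} (2000), 83--97; arXiv:math/0409465.

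\bibitem{Gl} J.~Gl\"ockle, \emph{An enlargeability obstruction for spacetimes with both big bang and big crunch}, arXiv:2111.02656.

\bibitem{GrL} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{HL} L.-H. Huang and D.~A. Lee, \emph{Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar}, J. Differential Geom. \textbf{126} (2024), 741--800.

\bibitem{LO1} E.~Ling and A.~Ohanyan, \emph{Examples of cosmological spacetimes without CMC Cauchy surfaces}, Lett. Math. Phys. \textbf{114} (2024), Paper No.~96.

\bibitem{LO2} E.~Ling and A.~Ohanyan, \emph{Vacuum cosmological spacetimes without CMC Cauchy surfaces}, in: Progress in Lorentzian geometry, Springer Proc. Math. Stat. \textbf{512} (2025), 231--238.

\bibitem{Mo} V.~Moncrief, \emph{Spacetime symmetries and linearization stability of the Einstein equations.~I}, J. Math. Phys. \textbf{16} (1975), 493--498.

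\bibitem{Ti} D.~Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology \textbf{9} (1970), 153--154.

\end{thebibliography}
\end{document}
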